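\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propose}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\numberwithin{equation}{section}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\m}{{\bf m}}
\newcommand{\longto}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\jump}{jump}

\title[Hilbert-Kunz density functions and reduction mod $p$]{Hilbert-Kunz density functions of reductions mod $p$ need not converge}
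\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a three dimensional normal graded domain $R$ over $\C$ and a graded ideal $I$ of finite colength such that, for every spread of $(R,I)$, the HK multiplicities of the closed fibers have no limit as the characteristic tends to infinity. The same holds for the HK density functions and the $F$-thresholds. In dimension two the HK multiplicities are known to converge. The example has one transcendental parameter, and the case of number fields is not settled here.

For an arbitrary graded pair we bound this failure: the closed fibers whose HK multiplicity exceeds the generic value in characteristic $p$ by at least $\delta$ lie over a hypersurface of degree $O(\delta^{-2})$, uniformly in $p$.

We also give an ideal and an element, over $\Q$, such that the element is outside the tight closure modulo every large prime, although adjoining it changes the HK multiplicity by an amount which tends to $0$.
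\end{abstract}

\maketitle

\section{Introduction}

A {\em graded pair} $(R,I)$ over an algebraically closed field $k$ will mean a finitely generated $\N$-graded domain $R$ of dimension $d\geq 2$ with $R_0=k$, together with a graded ideal $I$ of finite colength. Our subject is the behaviour of the Hilbert-Kunz (HK) invariants of such a pair under reduction mod $p$.

Suppose first that $k$ has characteristic $p>0$, and let $q$ run over the powers of $p$. The HK multiplicity $e_{HK}(R,I)=\lim_q \ell(R/I^{[q]})/q^d$ is due to Monsky [M1]. Trivedi [T2] refined it to a function when $R$ is standard graded, and Trivedi and Watanabe removed this hypothesis.

\vspace{8pt}
\noindent{\bf Theorem 1.1 of [TW]}.\quad {\em Let $n_0=\gcd\{m\mid R_m\neq 0\}$. The functions $x\mapsto q^{1-d}\ell(R/I^{[q]})_{n_0\lfloor xq\rfloor}$ converge uniformly to a continuous function $f_{R,I}$ with compact support, the HK density function, and $e_{HK}(R,I)=\int_0^\infty f_{R,I}(x)dx$.}
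\vspace{8pt}

Now let $k$ have characteristic $0$. A {\em spread} of $(R,I)$ is a model $(R_A,I_A)$ over a finitely generated $\Z$-algebra $A\subset k$ (see Notations~\ref{n1}). Each closed point $s\in\Spec A$ gives a graded pair $(R_s,I_s)$ of characteristic $p_s>0$. One would like to define the HK invariants of $(R,I)$ itself as
\begin{equation}\label{lim}
\lim_{p_s\to\infty}e_{HK}(R_s,I_s)\qquad\mbox{and}\qquad \lim_{p_s\to\infty}f_{R_s,I_s},
\end{equation}
for a suitable spread. Whether such limits exist is a basic problem of the subject, and the density function has been one of the tools for it ([T3]; see also [BLM] and [S]). In dimension two there is a complete answer.

\vspace{8pt}
\noindent{\bf Theorem [T1]}.\quad {\em If $(R,I)$ is a two dimensional standard graded pair of characteristic $0$ then, for a suitable spread, $e_{HK}(R_s,I_s)$ converges as $p_s\to\infty$.}
\vspace{8pt}

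The limit has also been computed in higher dimension for special rings, such as diagonal hypersurfaces and simple singularities ([GM], [CR]) and Segre products of two dimensional rings ([T3]). We show that the above theorem fails in dimension three. Here $c^I(\m)$ is the $F$-threshold of the graded maximal ideal with respect to $I$.

\begin{thm}\label{t1}{\em (Main Theorem)}.\quad There is a three dimensional standard graded pair $(R,I)$ over $\C$, where $R$ is normal and $\Proj R$ is a smooth rational surface, with the following property. For every spread there exist $\delta>0$ and $x_1>0$ such that, for every large prime $p$, there are closed points $s$ and $s'$ of characteristic $p$ with
\begin{enumerate}
\item $e_{HK}(R_s,I_s)\geq e_{HK}(R_{s'},I_{s'})+\delta$,
\item $f_{R_s,I_s}(x_1)\geq\delta$ and $f_{R_{s'},I_{s'}}(x_1)=0$,
\item $c^{I_s}(\m_s)\geq c^{I_{s'}}(\m_{s'})+\delta$.
\end{enumerate}
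In particular neither limit in (\ref{lim}) exists for any spread, even if $p_s$ is confined to an infinite set of primes.
\end{thm}

If one drops the requirement that $R$ be normal and standard graded, then (1) can be achieved with $I=\m$ (Corollary~\ref{c1}).

The scope of the theorem should be made clear. The pair is defined over $\Q(u)$, with $u$ transcendental. We do not decide whether the limits exist for pairs defined over a number field. Nor does the example exclude the weaker kind of convergence in which $s$ must eventually leave every proper closed subset of $\Spec A$. It does show that no single closed subset can be discarded once and for all.

Our second result bounds what has to be discarded, for every graded pair. If $A$ is smooth over $\Z$, a closed point $s$ lies on a unique component of $\Spec A/p_sA$. Let $\eta(s)$ be the generic point of this component, and put
$$\jump(s)=e_{HK}(R_s,I_s)-e_{HK}(R_{\eta(s)},I_{\eta(s)}).$$
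This is also the $L^1$ distance between the two density functions (Lemma~\ref{l1}).

\begin{thm}\label{t2} Let $(R_A,I_A)$ be a spread of a graded pair of characteristic $0$, and let $t_1,\ldots,t_r\in A$ be a transcendence basis. After inverting a nonzero element of $A$, there is a constant $C$ with the following property. For every prime $p$ and every $\delta>0$, some nonzero polynomial in $\F_p[t_1,\ldots,t_r]$ of degree at most $C/\delta^2$ vanishes at all closed points $s$ of characteristic $p$ with $\jump(s)\geq\delta$.
\end{thm}

For a fixed $p$, these points lie in a proper closed subset by Smirnov's semicontinuity theorem [S]. The new point is a bound on the degree which is independent of $p$. As a consequence, convergence over number fields would imply convergence in general, away from such hypersurfaces (Corollary~\ref{c2}).

The third result concerns tight closure. In dimension two the limit HK multiplicity characterizes solid closure [B1]. An element of the solid closure may be outside the tight closure for infinitely many primes [BK]. Whether it has to be inside for infinitely many primes is tied to Miyaoka's problem on strong semistability. In higher dimension we show that there may be no such primes.

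\begin{thm}\label{t3} There are a graded pair $(S,J)$ of characteristic $0$ and a homogeneous element $z\in S$, with a spread over a ring $\Z[1/n]$, such that $z\notin J_p^*$ for every prime $p\nmid n$, whereas
$$\lim_{p\to\infty}\big(e_{HK}(S_p,J_p)-e_{HK}(S_p,J_p+(z))\big)=0.$$
\end{thm}

We outline the proofs and indicate where the ideas come from.

In dimension two the density function is governed by Harder-Narasimhan filtrations on a curve. In characteristic $0$ their numerical data are constant on an open subset of the base, and Frobenius disturbs them only by $O(1/p)$. So jumps on a dense set of fibers, like those in Monsky's quartics [M2], disappear as $p\to\infty$.

In higher dimension we first show that the volume function of any divisor occurs as the last part of a density function (Proposition~\ref{p1}). Volumes were brought into HK theory by Brenner [B2], and ideals of the shape we use are familiar from the study of test ideals (see [AHP]). Next we use the discovery of Lesieutre [Le] that, on the plane blown up at ten points, nefness of an $\R$-divisor can fail on a countable dense union of subvarieties of the parameter space. Pan and Shen [PS] showed that volumes can jump in the same way. We need a version which is uniform in the characteristic. The Main Lemma~\ref{ML} gives an explicit one, where the jump occurs exactly when a parameter $u$ is a root of unity, and is bounded above and below in terms of the order of $u$ alone.

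For Theorem~\ref{t2} we show that a jump of size $\delta$ forces a certain determinant of degree $O(q^{d+1})$ to vanish to order at least a constant times $\delta^2q^{d+1}$. The tool is a higher derivation obtained from the implicit function theorem. Such derivations were recently used to bound $F$-signatures in [LP] and [AA].

Theorem~\ref{t3} is derived from a family which behaves, in all large characteristics at once, like the characteristic $2$ family of Brenner and Monsky [BM]. For related failures of nefness mod $p$ see Langer [La].

\section{Preliminaries}

\begin{notations}\label{n1} Let $(R,I)$ be a graded pair over a field $k$ of characteristic $0$. A spread consists of a finitely generated $\Z$-algebra $A\subset k$, a finitely generated graded $A$-algebra $R_A$ and a graded ideal $I_A$, which give $(R,I)$ on tensoring with $k$. We require that the graded pieces of $R_A$ and $R_A/I_A$ be free over $A$, and that the geometric fibers of $R_A$ be domains. By generic freeness and constructibility, any model has these properties after {\em shrinking} $A$, that is, after inverting a nonzero element.

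For any point $s\in\Spec A$, closed or not, $(R_s,I_s)$ is the fiber over an algebraic closure of the residue field. All the rings $R_s$ have the same Hilbert function.

If $(R,I)$ is a standard graded pair of characteristic $p$ then
$$c^I(\m)=\lim_{q\to\infty}\frac1q\max\{m\mid (R/I^{[q]})_m\neq 0\}.$$
\end{notations}

\begin{lemma}\label{l1} Let $(R_A,I_A)$ be a spread.
\begin{enumerate}
\item There is a constant $L$ such that, for all $p$ and $q=p^e$, the ring $(R_A/pR_A)/I_A^{[q]}$ vanishes in degrees $\geq Lq$. In particular the numbers $e_{HK}(R_s,I_s)$ are bounded.
\item If $\eta$ has characteristic $p$ and $s$ lies in the closure of $\eta$, then $f_{R_s,I_s}\geq f_{R_\eta,I_\eta}$.
\end{enumerate}
\end{lemma}
\begin{proof} (1)\quad Suppose $I_A$ has $\mu$ generators and contains $(R_A)_+^l$, and that $R_A$ is generated in degrees $\leq w$. An element of degree $\geq wl\mu q$ lies in $I_A^{\mu q}$, hence mod $p$ in $I_A^{[q]}$.

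(2)\quad The length of $(R_s/I_s^{[q]})_m$ is the dimension of the fiber at $s$ of a finitely generated $A/pA$-module, and this can only go up under specialization.
\end{proof}

\begin{notations}\label{n2} Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field. The volume of a divisor $D$ is
$$\vol(D)=\lim_{m\to\infty} n!\,h^0(X,mD)/m^n.$$
In any characteristic this limit exists, and it extends to a continuous function of degree $n$ on the space $N^1(X)_\R$ of numerical classes (see [LM]). It is positive exactly on the big classes, and does not decrease when an effective class is added.

If $X$ is a surface, $\sP$ denotes the positive cone, that is, the component of $\{\xi\mid\xi^2>0\}$ which contains the ample classes. We use the following standard facts.
\begin{enumerate}
\item[(a)] If $\xi,\xi'\in\overline{\sP}$ then $\xi\cdot\xi'\geq0$, and the inequality is strict if $\xi\in\sP$ and $\xi'\neq0$ (Hodge index theorem).
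\item[(b)] If $\xi\in\sP$ then $\vol(\xi)\geq\xi^2$ (Riemann-Roch). So the classes in $\overline{\sP}$ are pseudoeffective.
\item[(c)] A big class has positive intersection with every nonzero nef class.
\end{enumerate}
\end{notations}

\section{The HK density function and volumes of divisors}

In this section $A$ is a finitely generated $\Z$-algebra which is a domain of characteristic $0$, and $K$ is its quotient field. Let $X$ be a smooth, geometrically integral, projective $K$-variety of dimension $n\geq2$. Let $H$ be a very ample divisor such that $R=\oplus_{m\geq0}H^0(X,mH)$ is standard graded, and let $D$ be any divisor.

After shrinking $A$ these data extend over $A$, so that each $X_s$ is smooth, $H_s$ is very ample and $R_s$ is the section ring of $H_s$. We put
$$\tau_s=\sup\{y\in\R\mid D_s-yH_s \mbox{ is big}\}.$$

\begin{propose}\label{p1} After shrinking $A$, there are a graded ideal $I_A\subset R_A$ and an integer $a>n$ such that, for every $s\in\Spec A$ of positive characteristic, $I_s$ has finite colength and the following hold.
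\begin{enumerate}
\item For $x\geq a-1$ we have $f_{R_s,I_s}(x)=\vol\big(D_s+(a-x)H_s\big)/n!$.
\item If $\tau_s>-1$ then $c^{I_s}(\m_s)=a+\tau_s$. Moreover there is an integer $j_0$ such that $(R_s/I_s^{[q]})_m=0$ for $q\gg0$ and $m>(a+\tau_s)q+j_0$.
\end{enumerate}
\end{propose}

\begin{proof} Choose $b\geq2$ such that $D+bH$ is very ample, and choose $B\in|D+bH|$. Choose $b'$ such that $G=b'H-B$ is globally generated. As $K$ is infinite, $\sO_X(G)$ is generated by $n+1$ sections
$$g_0,\ldots,g_n\in H^0(X,G)\subset R_{b'},$$
and there are $x_1,\ldots,x_n\in R_1$ with no common zero on $B$. Finally choose $l\geq1$ such that $N_j=lH-B-jG$ is ample for $0\leq j\leq n+1$. Put
$$I=(g_0,\ldots,g_n,\;x_1^l,\ldots,x_n^l)\qquad\mbox{and}\qquad a=nl+b.$$
We shrink $A$ so that these choices keep their properties on all fibers. The generators of $I$ have no common zero on $X_s$, so $I_s$ has finite colength. From now on we work on one fiber of characteristic $p$, and drop the subscript $s$.

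\vspace{5pt}
\noindent{\bf Claim}.\quad For $q\gg0$ and $m\geq(a-1)q$,
\begin{equation}\label{e1}
\ell(R/I^{[q]})_m=h^0\big(X,K_X+qD+(aq-m)H\big).
\end{equation}

\noindent{\underline{Proof of the claim}}:\quad For $q\gg0$ the sheaves $\sO_X(qH)$ and $\sO_X(qN_j)$ are $0$-regular with respect to $H$. So their twists by nonnegative multiples of $H$ have no higher cohomology.

Let $m'\geq lq$. The Koszul complex of $g_0^q,\ldots,g_n^q\in H^0(X,qG)$, twisted by $m'H-qB$, is exact. Its $j^{th}$ term is a sum of copies of $\sO_X(qN_j+(m'-lq)H)$. Hence it stays exact on global sections, which gives
$$(g_0^q,\ldots,g_n^q)_{m'}=H^0(X,m'H-qB).$$
From the sequence $0\to\sO_X(-qB)\to\sO_X\to\sO_{qB}\to0$ we now get, for $m'\geq lq$,
\begin{equation}\label{e2}
\big(R/(g_0^q,\ldots,g_n^q)\big)_{m'}=H^0(\sO_{qB}(m'H)),\qquad H^i(\sO_{qB}(m'H))=0\quad(i>0).
\end{equation}

Next consider the exact Koszul complex of $x_1^{lq},\ldots,x_n^{lq}$ on the scheme $qB$:
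$$0\longto\sK_n\longto\cdots\longto\sK_0\longto0,\qquad \sK_j=\sO_{qB}((m-jlq)H)^{\oplus\binom nj}.$$
For $j\leq n-1$ we have $m-jlq\geq lq$. Therefore (\ref{e2}) gives
$$(R/I^{[q]})_m={\rm coker}\big(H^0(\sK_1)\to H^0(\sK_0)\big)\simeq H^{n-1}(\sK_n).$$
As $m-nlq\geq q$, the divisor $(m-nlq)H$ has no higher cohomology, and so
$$H^{n-1}(\sK_n)\simeq H^n\big(X,(m-nlq)H-qB\big).$$
Since $B\sim D+bH$, the claim follows by Serre duality.

\vspace{5pt}
(1)\quad Let $m=\lfloor xq\rfloor$ and choose $y_1,y_2\in\Z[1/p]$ with $y_1<a-x<y_2$. For $q\gg0$ the right side of (\ref{e1}) lies between $h^0(X,q(D+y_1H))$ and $h^0(X,q(D+y_2H))$. Divide by $q^n$ and use the continuity of the volume.

(2)\quad Choose $j_0\geq0$ such that $j_0H-K_X$ is ample. If the right side of (\ref{e1}) is nonzero then $qD-(m-aq-j_0)H$ is big, hence $m\leq(a+\tau_s)q+j_0$. This proves the vanishing statement and the inequality $c^I(\m)\leq a+\tau_s$. By (1), $f_{R,I}$ is positive on $[a-1,a+\tau_s)$, which gives the other inequality.
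\end{proof}

\section{The Main Theorem}

Here we deduce the Main Theorem from Theorem~\ref{t2} and from a lemma about a family of rational surfaces. The lemma is proved in Section~5, and Theorem~\ref{t2} in Section~6; neither proof uses the Main Theorem.

\begin{notations}\label{n3} Let $k$ be an algebraically closed field of any characteristic. The plane cubic $xyz=x^3-y^3$ has a node at $(0:0:1)$, and its smooth points are
$$P(v)=(v:v^2:1-v^3),\qquad v\in k^*.$$
Let $u\in k^*$ have multiplicative order $N$, where $9\leq N\leq\infty$. Put
$$(w_1,\ldots,w_{10})=(1,1,2,3,\ldots,9).$$
We blow up $\P^2$ ten times, the $i^{th}$ center being the point $P(u^{w_i})$ on the strict transform of the cubic. Thus the second center is infinitely near to the first, and the others are distinct points of the plane. Call the resulting surface $X_u$.

Let $h$ be the class of a line and let $e_1,\ldots,e_{10}$ be the total transforms of the exceptional curves. The strict transform $E$ of the cubic is isomorphic to the cubic, and
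$$E=3h-\textstyle\sum_i e_i=-K_{X_u},\qquad E^2=-1.$$
We put
$$\alpha=e_1-e_2,\qquad \beta=10h-3\textstyle\sum_i e_i,\qquad \gamma=\beta-\sqrt5\,\alpha.$$
The classes $E$, $\alpha$, $\beta$ are pairwise orthogonal, with $\alpha^2=-2$ and $\beta^2=10$. Hence $\gamma^2=0$ and $\gamma\cdot h=10$, so that $\gamma\in\overline{\sP}$. We identify all the spaces $N^1(X_u)_\R$ by means of the basis $h,e_1,\ldots,e_{10}$.
\end{notations}

\begin{lemma}\label{ML}{\em (Main Lemma)}.\quad Put $\epsilon_N=7290/N^2$, with $\epsilon_\infty=0$.
\begin{enumerate}
\item The class $\gamma+\epsilon_Nh$ is nef on $X_u$.
\item If $N=\infty$ then $j(\beta-\alpha)-E$ is ample for $j\gg0$.
\item If $N<\infty$ then there is a class $\gamma_N\in\sP$, depending only on $N$, such that $\gamma-\gamma_N$ is the class of an effective $\R$-divisor on $X_u$. In particular $\gamma$ is big.
\end{enumerate}
\end{lemma}

Now let $u$ be an indeterminate and $A=\Z[u,1/\Delta]$, where $\Delta\in\Z[u]$ is a nonzero multiple of $u\prod_{j=1}^8(u^j-1)$. Shrinking $A$ amounts to replacing $\Delta$ by a multiple. Blowing up ten sections of $\P^2_A$ in succession gives a smooth family whose geometric fibers are the surfaces above. For $s\in\Spec A$ let $N(s)$ be the order of $u$ in the residue field at $s$.

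By Lemma~\ref{ML}~(2) there are positive integers $\mu$, $\nu$ such that
$$H=\mu(\beta-\alpha)-\nu E$$
is very ample on the generic fiber and has a standard graded section ring. We apply Proposition~\ref{p1} to $H$ and
$$D=\nu E-\mu\alpha,$$
and obtain $(R_A,I_A)$ and an integer $a$. Let $\theta=1/(\sqrt5-1)$ and $x_0=a-\theta$. Then $0<\theta<1$ and
\begin{equation}\label{e3}
D+\theta H=\mu\theta\,\gamma+\nu(1-\theta)E.
\end{equation}

\begin{propose}\label{p2} There is a constant $C_0$, and for each finite $N\geq9$ there are a number $y_N>0$ and a positive continuous function $\phi_N$ on $[0,y_N)$, such that for every $s\in\Spec A$ of positive characteristic
\begin{enumerate}
\item $x_0\leq c^{I_s}(\m_s)\leq x_0+C_0/N(s)^2$,
\item if $N(s)=N<\infty$ then $f_{R_s,I_s}(x_0+y)\geq\phi_N(y)$ for $0\leq y<y_N$, and so $c^{I_s}(\m_s)\geq x_0+y_N$.
\end{enumerate}
\end{propose}

\begin{proof} (1)\quad The class (\ref{e3}) is pseudoeffective, so $\tau_s\geq-\theta>-1$. Suppose $D+\theta H-yH$ is big, where $y>0$. Intersect it with the nef class $\gamma+\epsilon_{N(s)}h$. Since $\gamma^2=\gamma\cdot E=0$, we get
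$$y\,(\gamma\cdot H)\leq\epsilon_{N(s)}(10\mu+3\nu).$$
As $\gamma\cdot H>0$, the assertion follows from Proposition~\ref{p1}~(2).

(2)\quad Choose $y_N>0$ such that $\mu\theta\gamma_N-yH\in\sP$ for $0\leq y<y_N$. This is a numerical condition, so $y_N$ does not depend on $s$. By (\ref{e3}) and Lemma~\ref{ML}~(3), the class $D+\theta H-yH$ is the sum of $\mu\theta\gamma_N-yH$ and an effective class. By Proposition~\ref{p1}~(1) and Notations~\ref{n2}~(b), we may take $\phi_N(y)=\frac12(\mu\theta\gamma_N-yH)^2$.
\end{proof}

\noindent{\underline{Proof of the Main Theorem~\ref{t1}}}:\quad Embed $A$ in $\C$ by sending $u$ to a transcendental number, and let $(R,I)$ be the resulting pair. The ring $R$ is the section ring of a very ample divisor on a smooth rational surface, so it is normal of dimension three. We shrink $A$ so that Theorem~\ref{t2} applies with $t_1=u$.

\vspace{5pt}
\noindent{\bf Claim}.\quad Let $U\subset\Spec A$ be a nonempty open set. There are $\delta$ and $x_1$ such that, for every large $p$, the assertions (1), (2) and (3) hold for two closed points $s,s'\in U$ of characteristic $p$.

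\vspace{5pt}
\noindent{\underline{Proof of the claim}}:\quad We may assume that $U=\Spec\Z[u,1/\Delta']$. Fix $N\geq9$ such that the $N^{th}$ cyclotomic polynomial does not divide $\Delta'$. Let $p$ be a prime dividing neither $N$ nor the resultant of these two polynomials. A primitive $N^{th}$ root of unity in $\overline{\F}_p$ then defines a closed point $s\in U$ with $N(s)=N$.

The point $\eta=\eta(s)$ has residue field $\F_p(u)$, so $N(\eta)=\infty$. By Proposition~\ref{p2}~(1), $f_{R_\eta,I_\eta}$ vanishes on $(x_0,\infty)$. By Lemma~\ref{l1}~(2) and Proposition~\ref{p2}~(2),
$$\jump(s)=\int_0^\infty\big(f_{R_s,I_s}-f_{R_\eta,I_\eta}\big)\geq\delta_N:=\int_0^{y_N}\phi_N(y)dy>0.$$
Note that $\delta_N$ does not depend on $p$.

The set $U$ has infinitely many closed points of characteristic $p$. By Theorem~\ref{t2} only finitely many of them have $\jump\geq\delta_N/2$. Also $u$ has bounded order at only finitely many of them. So we can choose a closed point $s'\in U$ of characteristic $p$ with
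$$\jump(s')<\delta_N/2\qquad\mbox{and}\qquad C_0/N(s')^2<y_N/2.$$
Put $x_1=x_0+y_N/2$. Then $c^{I_{s'}}(\m_{s'})<x_1$, hence $f_{R_{s'},I_{s'}}(x_1)=0$. Since $\eta(s')=\eta$, the claim holds with $\delta=\min\{\delta_N/2,\ \phi_N(y_N/2),\ y_N/2\}$.

\vspace{5pt}
Now take an arbitrary spread of $(R,I)$, over a ring $A'\subset\C$. The two spreads become isomorphic over some finitely generated ring $A''\subset\C$ containing $A$ and $A'$. By Chevalley's theorem, the image of $\Spec A''$ in $\Spec A$ contains a nonempty open set $U$. Every closed point of $U$ lifts to a closed point of $\Spec A''$. The latter has a finite residue field, so it maps to a closed point of $\Spec A'$, and the geometric fibers at these three points are isomorphic. Hence the theorem follows from the claim.\hfill$\Box$

\section{Proof of the Main Lemma}

We keep Notations~\ref{n3} and write $X=X_u$. The first two lemmas use standard arguments for surfaces with an anticanonical curve (compare [H]).

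\begin{lemma}\label{l2} Let $\xi=dh-\sum_im_ie_i$ be an integral class with $\xi\cdot E=0$. Then $\sO_X(\xi)|_E$ is trivial if and only if $u^{\sum_i m_iw_i}=1$.
\end{lemma}
\begin{proof} The curve $E$ is the projective $v$-line with $0$ and $\infty$ identified. Therefore a divisor $\sum_j n_jP(v_j)$ of degree $0$ is principal if and only if $\prod_j(v-v_j)^{n_j}$ has the same value at $0$ and $\infty$, that is, if and only if $\prod_jv_j^{n_j}=1$.

A line $z=c_1x+c_2y$ meets the cubic at the roots of $v^3+c_2v^2+c_1v-1$, and their product is $1$. The class $e_i$ restricts to the point $P(u^{w_i})$. The lemma follows.
\end{proof}

\begin{lemma}\label{l3} Let $\Gamma\neq E$ be an irreducible curve on $X$, whose class is not $\alpha$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\Gamma$ or $\Gamma+E$ is a nonzero element of $\overline{\sP}$.
\item[(b)] $N<\infty$, $\Gamma^2=-2$ and $h\cdot\Gamma\geq N/27$.
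\end{enumerate}
\end{lemma}
\begin{proof} If $\Gamma^2\geq0$ then (a) holds. Let $\Gamma^2<0$. We have $E\cdot\Gamma\geq0$, and by adjunction $\Gamma^2-E\cdot\Gamma$ is even and at least $-2$. So $(\Gamma^2,E\cdot\Gamma)$ is $(-1,1)$ or $(-2,0)$. In the first case $\Gamma+E$ is effective and $(\Gamma+E)^2=0$, which gives (a).

In the second case write $\Gamma=dh-\sum_im_ie_i$. The only $(-2)$-curve contracted by $X\to\P^2$ has class $\alpha$. Hence $d>0$, $m_i\geq0$ and $\sum_im_i=3d$, so that
$$0<\textstyle\sum_im_iw_i\leq27d.$$
As $\Gamma$ is disjoint from $E$, Lemma~\ref{l2} shows that $N$ is finite and divides $\sum_im_iw_i$. This gives (b).
\end{proof}

\noindent{\underline{Proof of the Main Lemma~\ref{ML}}}:

(1)\quad The class $h$ is nef. We have $\gamma\cdot E=0$ and $\gamma\cdot\alpha=2\sqrt5$. By Notations~\ref{n2}~(a), $\gamma\cdot\Gamma\geq0$ for the curves of type (a) in Lemma~\ref{l3}.

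Let $\Gamma=dh-\sum_im_ie_i$ be of type (b), so that $\sum_im_i^2=d^2+2$. Write $\gamma=10h-\sum_in_ie_i$, where $\sum_in_i^2=100$. By the Cauchy-Schwarz inequality,
$$\gamma\cdot\Gamma\geq10\big(d-\sqrt{d^2+2}\big)\geq-10/d.$$
Since $d\geq N/27$, we have $\epsilon_N(h\cdot\Gamma)=7290d/N^2\geq10/d$. This proves (1).

\vspace{5pt}
(2)\quad Put $\xi=\beta-\alpha$. Then $\xi^2=8$, $\xi\in\sP$, $\xi\cdot E=0$ and $\xi\cdot\alpha=2$. There are no curves of type (b), so $\xi\cdot\Gamma>0$ for every irreducible curve $\Gamma\neq E$.

As $\xi$ is big, we can write $\xi=\xi'+\xi''$, with $\xi'$ an ample and $\xi''$ an effective $\Q$-divisor. For $j\gg0$ the class $j\xi'-E$ is ample, so $j\xi-E$ is positive on the curves outside the support of $\xi''$. It has degree $1$ on $E$. For $j\gg0$ it is positive on the finitely many remaining curves, and its square is $8j^2-1>0$. So it is ample by Nakai's criterion.

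\vspace{5pt}
(3)\quad Since $5N^2$ is not a square, Pell's equation provides positive integers $x$, $y$ with
$$x^2-5y^2=1\qquad\mbox{and}\qquad N\mid y.$$
Fix such a solution and put $\alpha_N=y\beta-x\alpha$. Then
$$\alpha_N^2=-2,\qquad \alpha_N\cdot E=0,\qquad \alpha_N\cdot h=10y>0.$$

We show that $\alpha_N$ is effective. By Lemma~\ref{l2} both $\alpha$ and $y\beta$ are trivial on $E$. So there is an exact sequence
$$0\longto\sO_X(\alpha_N+K_X)\longto\sO_X(\alpha_N)\longto\sO_E\longto0.$$
The classes $-\alpha_N$ and $K_X-\alpha_N$ are negative on $h$, so by Serre duality the first two sheaves have no $H^2$. Therefore $h^1(X,\alpha_N)\geq h^1(\sO_E)=1$. By Riemann-Roch $\chi(X,\alpha_N)=1+\alpha_N^2/2=0$. Hence $h^0(X,\alpha_N)\geq1$.

Now let $\lambda=\sqrt5\,(x-\sqrt5\,y)>0$. Then $\gamma\cdot\alpha_N=10y-2\sqrt5\,x=-2\lambda$. The class $\gamma_N=\gamma-\lambda\alpha_N$ satisfies
$$\gamma_N^2=2\lambda^2>0\qquad\mbox{and}\qquad\gamma_N\cdot\gamma=2\lambda^2>0.$$
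Hence $\gamma_N\in\sP$, and $\gamma-\gamma_N=\lambda\alpha_N$ is effective.\hfill$\Box$

\section{A bound on the jumping locus, uniform in $p$}

In this section we prove Theorem~\ref{t2}. The pair $(R,I)$ is now an arbitrary graded pair of dimension $d$ and characteristic $0$. If $r=0$ then $\eta(s)=s$, so we assume $r\geq1$.

\begin{notations}\label{n4} Every nonzero element of $A$ divides a nonzero element of $\Z[t]=\Z[t_1,\ldots,t_r]$. So all shrinkings can be made by inverting a polynomial $\Delta\in\Z[t]$. We choose $\Delta$ such that
\begin{enumerate}
\item $A$ is finite \'etale over $B=\Z[t,1/\Delta]$,
\item $R_A$ is finite over a polynomial subring $P=B[x_1,\ldots,x_d]$, where the $x_i$ are homogeneous of positive degree.
\end{enumerate}
Note that $R_A\subset R$ is a domain. The constants $C_1,C_2,\ldots$ below do not depend on $p$, $q$ or the point under consideration.
\end{notations}

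The following lemma is a form of the implicit function theorem (compare [LP]).

\begin{lemma}\label{l4} There are a nonzero element $c\in R_A$ and a ring homomorphism $\Psi:R_A\to R_A[[T_1,\ldots,T_r]]$ which is the identity modulo $(T)$ and satisfies $\Psi(t_i)=t_i+cT_i$.
\end{lemma}
\begin{proof} Let $\zeta\in R_A$ generate the quotient field of $R_A$ over that of $P$. Let $G(t,x,Z)\in P[Z]$ be its minimal polynomial, and put $g=G_Z(t,x,\zeta)\neq0$. Since $P$ is normal and $R_A$ is integral over $P$, the classical description of the different gives $gR_A\subset P[\zeta]$. Put $c=g^3$. By Taylor expansion,
$$G(t+g^3T,\,x,\,\zeta+g^2W)=g^3\big(W+\Phi(T,W)\big),\qquad\Phi\in(T,W^2)R_A[[T]][W].$$
By Hensel's lemma the right side has a root $w\in(T)R_A[[T]]$. So $t\mapsto t+cT$, $x\mapsto x$, $\zeta\mapsto\zeta+g^2w$ defines a homomorphism $\Psi:P[\zeta]\to R_A[[T]]$, and
$$\Psi(y)\in y+g^2(T)R_A[[T]]\qquad\mbox{for all }y\in P[\zeta].$$
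In particular $\Psi(g)/g\in1+(T)R_A[[T]]$, and $\Psi$ extends to $P[\zeta]_g\to(R_A)_g[[T]]$. For $y\in R_A$ we have $\Psi(y)=\Psi(gy)/\Psi(g)\in y+(T)R_A[[T]]$.
\end{proof}

Let $c_0$ be the nonzero homogeneous component of $c$ of lowest degree. We shrink $A$ once more, so that the graded pieces of $R_A/c_0R_A$ are free over $A$.

Fix a prime $p$ which is not a unit in $B$, and let $k=\overline{\F}_p$. For $q=p^e$ consider the graded ring
$$M=(R_A\otimes_\Z k)/I_A^{[q]}.$$
It is a finitely generated module over $B_k=k[t,1/\Delta]$. Let $\rho$ be its rank. For $b\in k^r$ with $\Delta(b)\neq0$, put $M_b=M/(t-b)M$.

Since $A$ is finite \'etale over $B$, the ring $M_b$ is the product of the rings $R_s/I_s^{[q]}$, where $s$ runs over the $k$-points of $\Spec A$ above $b$. Likewise $\rho$ is the sum, over the same points, of the lengths of $R_{\eta(s)}/I_{\eta(s)}^{[q]}$. Therefore
\begin{equation}\label{e4}
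\lim_{q\to\infty}\frac{\dim_kM_b-\rho}{q^d}=\sum_{s\mapsto b}\jump(s),
\end{equation}
and each term of the sum is nonnegative.

The next lemma says that a jump at $b$ persists on a thick neighbourhood of $b$.

\begin{lemma}\label{l5} Let $v\in k^r$ be nonzero, and let $M'=M\otimes_{k[t]}k[\lambda]$ be the restriction of $M$ to the line $t=b+\lambda v$. Then
$$\dim_k\lambda^jM'/\lambda^{j+1}M'\geq\dim_kM_b-C_1jq^{d-1}\qquad\mbox{for }0\leq j<q.$$
\end{lemma}
\begin{proof} Substitute $T_i=v_iT$ in $\Psi\otimes k$. For $y\in I_A$ we have $\Psi(y^q)\equiv y^q$ modulo $T^q$. Also $\Psi$ fixes the linear equations of the line. So it induces a ring homomorphism
$$\Psi':M'\longto M'[T]/(T^q),\qquad\Psi'(\lambda)=\lambda+cT,$$
which is the identity modulo $T$.

Suppose $\lambda^jy=\lambda^{j+1}y'$ in $M'$. Apply $\Psi'$ and reduce modulo $\lambda$ to get
$$c^jT^j\Psi'(y)=c^{j+1}T^{j+1}\Psi'(y')\quad\mbox{in}\quad M_b[T]/(T^q).$$
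The coefficient of $T^j$ gives $c^jy=0$ in $M_b$. Thus the kernel of the surjection $M_b\to\lambda^jM'/\lambda^{j+1}M'$, given by multiplication by $\lambda^j$, is contained in $(0:_{M_b}c^j)$.

The lowest homogeneous component of an element killed by $c$ is killed by $c_0$. Hence
$$\dim_k(0:_{M_b}c^j)\leq j\dim_k(0:_{M_b}c)\leq j\dim_k(0:_{M_b}c_0)=j\dim_kM_b/c_0M_b.$$
All the rings $R_s/c_0R_s$ have the Hilbert function of $R/c_0R$, which has dimension at most $d-1$. So Lemma~\ref{l1}~(1) gives $\dim_kM_b/c_0M_b\leq C_1q^{d-1}$.
\end{proof}

\begin{lemma}\label{l6} The Fitting ideal ${\rm Fitt}_\rho(M)\subset B_k$ contains a nonzero polynomial $Q_q\in k[t]$ of degree at most $C_2q^{d+1}$.
\end{lemma}
\begin{proof} Present the graded $P$-module $R_A$ as the cokernel of a homogeneous matrix $F_0$, with values in a graded free module $V$. Let $f_1,\ldots,f_\mu$ be homogeneous generators of $I_A$, and lift multiplication by $f_i$ to a homogeneous endomorphism $F_i$ of $V$. Then $M$ is the quotient of $V\otimes k$ by the images of $F_0,F_1^q,\ldots,F_\mu^q$.

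By Lemma~\ref{l1}~(1) we may discard the degrees $\geq Lq$. Using monomials in $x$ as bases, we get a presentation matrix of the $B_k$-module $M$ with at most $C_3q^d$ rows. Its entries are coefficients, with respect to $x$, of entries of $F_0$ or of the $F_i^q$. After multiplication by a common power of $\Delta$ they are polynomials in $t$ of degree at most $C_4q$. Take for $Q_q$ a nonzero minor of the largest possible size (or $Q_q=1$ if the matrix is zero).
\end{proof}

\noindent{\underline{Proof of Theorem~\ref{t2}}}:\quad We may increase $C_1$ so that it exceeds all the numbers $e_{HK}(R_s,I_s)$, and then assume $\delta\leq C_1$. Let $\Sigma\subset k^r$ be the image of the set of $k$-points $s$ with $\jump(s)\geq\delta$. Let $\Sigma'$ be a finite nonempty subset of $\Sigma$. By (\ref{e4}), for $q\gg0$,
$$\dim_kM_b-\rho\geq\tfrac23\delta q^d\qquad\mbox{for all }b\in\Sigma'.$$

Take $b\in\Sigma'$ and any line through $b$, as in Lemma~\ref{l5}. The $k[[\lambda]]$-module $M'\otimes k[[\lambda]]$ is a direct sum of cyclic modules, and its rank is at least $\rho$. Fitting ideals commute with base change. Therefore
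$$\ord_\lambda Q_q(b+\lambda v)\geq\sum_{j\geq0}\big(\dim_k\lambda^jM'/\lambda^{j+1}M'-\rho\big),$$
where all the terms are nonnegative. Indeed, if the rank is $\rho$ then the sum is the length of the torsion, and otherwise both sides are infinite.

By Lemma~\ref{l5}, the terms with $j\leq\delta q/(3C_1)$ are at least $\delta q^d/3$. Since the line was arbitrary, $Q_q$ has multiplicity at least
$$n_q=\lceil\delta^2q^{d+1}/(9C_1)\rceil$$
at every point of $\Sigma'$.

Let ${\bf a}$ be the homogeneous ideal of $\Sigma'\subset\P^r$. The homogenization of $Q_q$ lies in the symbolic power ${\bf a}^{(n_q)}$. By the theorem of Hochster and Huneke [HH3], ${\bf a}^{(rm)}\subset{\bf a}^m$ for all $m$. Hence ${\bf a}$ contains a nonzero form of degree at most $C_2q^{d+1}/\lfloor n_q/r\rfloor$. For $q\gg0$ this is at most $C/\delta^2$, where $C=10rC_1C_2$.

Thus every finite subset of $\Sigma$ lies on a hypersurface of degree at most $C/\delta^2$. The polynomials of such degree form a finite dimensional vector space, so the same holds for $\Sigma$. Finally $\Sigma$ is stable under ${\rm Gal}(k/\F_p)$, so the polynomial can be chosen over $\F_p$.\hfill$\Box$

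\section{Applications and examples}

\subsection{The maximal ideal, and the case of number fields}

\begin{cor}\label{c1} There is a three dimensional graded domain $S$ over $\C$ such that assertion (1) of the Main Theorem holds for the pair $(S,\m)$.
\end{cor}
\begin{proof} Let $(R_A,I_A)$ be as in Section~4, and let $S_A\subset R_A$ be the $A$-subalgebra generated by the five generators of $I_A$. Then $R_A$ is finite over $S_A$, and the irrelevant ideal of $S_A$ generates $I_A$.

Shrink $A$ so that the graded pieces of $S_A$ and $R_A/S_A$ are free. Then each $S_s\subset R_s$ is a finite extension of graded domains. Its degree $\rho$ is determined by the two Hilbert functions, so does not depend on $s$. We have $e_{HK}(R_s,I_s)=\rho\,e_{HK}(S_s,\m_s)$ (see [TW, Theorem~1.1]). Now the claim in the proof of the Main Theorem, and the paragraph after it, apply to $S_A$.
\end{proof}

\begin{cor}\label{c2} Suppose that the first limit in (\ref{lim}) exists for every graded pair over $\overline{\Q}$. Then, for every graded pair of characteristic $0$ and a suitable spread, $e_{HK}(R_{\eta(s)},I_{\eta(s)})$ converges as $p_s\to\infty$.
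\end{cor}
\begin{proof} Take $A$ and $C$ as in Section~6, and let $\delta>0$. Choose a finite set $\Sigma\subset\Z^r$, on which $\Delta$ does not vanish, and which lies on no hypersurface of degree at most $C/\delta^2$. Both properties persist modulo large $p$. Let $z_1,\ldots,z_l$ be the points of $\Spec(A\otimes\Q)$ above $\Sigma$. Let $\lambda_i$ be the limit HK multiplicity of the fiber at $z_i$, and put $\lambda=\min_i\lambda_i$.

Let $F$ be the algebraic closure of $\Q$ in the quotient field of $A$. For large $p$, the components $Y$ of $\Spec A/pA$ are the fibers of $\Spec A$ over the primes of $F$ dividing $p$. Hence each $Y$ meets the closure of each $z_i$. If $\eta$ is the generic point of $Y$, then Lemma~\ref{l1}~(2) gives $e_{HK}(R_\eta,I_\eta)\leq\lambda+o(1)$.

On the other hand $Y$ maps onto $\Spec B/pB$. By Theorem~\ref{t2} some point $s\in Y$ above $\Sigma$ has $\jump(s)<\delta$. As $A$ is flat over $B$, this point lies in the closure of some $z_i$. So $e_{HK}(R_\eta,I_\eta)\geq\lambda-\delta-o(1)$. Since $\delta$ is arbitrary, the limit exists.
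\end{proof}

\subsection{Tight closure}

The critical degree $x_0$ of Section~4 is irrational. To get a statement about a single element we first make it an integer, by playing two copies of $\gamma$ against each other.

Let $X$ be the family of surfaces over $A=\Z[u,1/\Delta]$ from Section~4. For real $j$ consider the class
$$L_j=(\beta-j\alpha,\ j\beta-5\alpha)\in N^1(X)_\R\oplus N^1(X)_\R=N^1(X\times X)_\R.$$
Let $\pi:W=\P(L_2\oplus L_3)\to X\times X$, and let $D$ be the tautological class, so that $\pi_*\sO(mD)={\rm Sym}^m(L_2\oplus L_3)$. Choose an ample divisor $F$ on $X\times X$ such that $D+\pi^*F$ is ample, and let $H$ be a large multiple of $D+\pi^*F$. From now on $(R_A,I_A)$, $a$ and $\tau_s$ are the data given by Proposition~\ref{p1} for $(W,H,D)$. The rings $R_s$ have dimension $6$, and $a\geq6$.

\begin{lemma}\label{l7} There is a constant $C_5$ such that $0\leq\tau_s\leq C_5/N(s)^2$ for all $s$. If $N(s)$ is finite then $\tau_s>0$.
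\end{lemma}
\begin{proof} The class $D-\pi^*L_j$ is effective for $j=2,3$, hence for all $j\in[2,3]$. The class $L_{\sqrt5}=(\gamma,\sqrt5\gamma)$ is pseudoeffective. So $D$ is pseudoeffective, that is, $\tau_s\geq0$. If $N(s)<\infty$ then $L_{\sqrt5}$ is big by the Main Lemma, and
$$D-y(D+\pi^*F)=(1-y)(D-\pi^*L_{\sqrt5})+\pi^*\big((1-y)L_{\sqrt5}-yF\big)$$
is pseudoeffective for small $y>0$. Hence $\tau_s>0$.

For the upper bound put $\epsilon=\epsilon_{N(s)}$ and
$$\psi_\epsilon(\xi_1,\xi_2)=(\gamma+\epsilon h)\cdot(\sqrt5\,\xi_1+\xi_2).$$
By the Main Lemma and the K\"unneth formula, $\psi_\epsilon$ is nonnegative on effective divisors. We have $\sqrt5(\beta-j\alpha)+(j\beta-5\alpha)=(\sqrt5+j)\gamma$. Therefore $0\leq\psi_\epsilon(L_j)\leq60\epsilon$ for $j\in[2,3]$.

Suppose that $D-y(D+\pi^*F)$ is big, where $y>0$ is rational. Then $y<1$, and $(1-y)L_j-yF$ is an effective $\Q$-divisor class for some $j\in[2,3]$. Hence $y\psi_0(F)\leq y\psi_\epsilon(F)\leq60\epsilon$. As $\psi_0(F)>0$, this gives the bound.
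\end{proof}

Shrink $A$ so that $2$ is a unit, and so that there are $x_1,\ldots,x_6\in(R_A)_1$ forming a system of parameters on every fiber. Take one indeterminate $y_\sigma$ for each monomial $x^\sigma$ of degree $2a$, and put
$$G=\sum_\sigma y_\sigma x^\sigma,\qquad S_A=R_A[y,z]/(z^2-G),\qquad J_A=I_AS_A+(y),$$
where $\deg y_\sigma=2$ and $\deg z=a+1$. As $G$ is linear in $y$ it is not a square, so each $(S_s,J_s)$ is a graded pair.

\begin{propose}\label{p3} Let $s\in\Spec A$ have positive characteristic.
\begin{enumerate}
\item $z\in J_s^*$ if and only if $N(s)=\infty$.
\item $0\leq e_{HK}(S_s,J_s)-e_{HK}(S_s,J_s+(z))\leq C_6/N(s)^{12}$, where $C_6$ does not depend on $s$.
\end{enumerate}
\end{propose}

\begin{proof} We drop the subscript $s$ from the rings and ideals.

\vspace{5pt}
\noindent{\bf Claim}.\quad For $c\in R$, we have $cz^q\in J^{[q]}$ if and only if $c\,(x_1,\ldots,x_6)^{a(q-1)}\subset I^{[q]}$.

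\vspace{5pt}
\noindent{\underline{Proof of the claim}}:\quad The ring $S/J^{[q]}$ is free over $R/I^{[q]}$, with basis the monomials $y^\kappa$ and $y^\kappa z$ in which all exponents of $y$ are less than $q$. For $q=p^e$ we have
$$z^q=z\,G^{(q-1)/2}=z\prod_{i=0}^{e-1}\big(G^{(p-1)/2}\big)^{p^i}.$$
In $G^{(p-1)/2}$ all multinomial coefficients are nonzero, and all exponents of $y$ are less than $p$. So the terms of the expanded product involve distinct members of the basis. Up to nonzero scalars their coefficients are the products $\prod_im_i^{p^i}$, where the $m_i$ run over all monomials in $x$ of degree $a(p-1)$.

It remains to see that every monomial of degree $a(q-1)$ is such a product. Write it as $m_0m^p$, with all exponents of $m_0$ less than $p$. Then $\deg m_0\equiv a(p-1)$ mod $p$, and
$$\deg m_0\leq6(p-1)\leq a(p-1)\leq a(q-1).$$
By moving $p^{th}$ powers of variables from $m^p$ to $m_0$ we can make $\deg m_0=a(p-1)$. Then $\deg m=a(q/p-1)$, and the claim follows by induction on $e$.

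\vspace{5pt}
By the claim and Proposition~\ref{p1}~(2), for $q\gg0$,
\begin{equation}\label{e5}
R_m\,z^q\subset J^{[q]}\qquad\mbox{for all }m>\tau_sq+a+j_0.
\end{equation}

(1)\quad If $N(s)=\infty$ then $\tau_s=0$, and (\ref{e5}) gives $z\in J^*$.

Conversely suppose $z\in J^*$. The ring $S_{x_i}$ is a polynomial ring over the regular ring $R_{x_i}$, because the equation $z^2=G$ can be solved for the coefficient of $x_i^{2a}$. By [HH2, Theorem~6.1] a power of each $x_i$ is therefore a test element of $S$. The claim now gives $(x_1,\ldots,x_6)^{aq+j_1}\subset I^{[q]}$, with $j_1$ independent of $q$. Since $R$ is finite over $k[x_1,\ldots,x_6]$, we get $a+\tau_s=c^I(\m)\leq a$. By Lemma~\ref{l7}, $N(s)=\infty$.

(2)\quad Let $n_1$ be the number of the variables $y_\sigma$, so that $\dim S=n_1+6$. By (\ref{e5}),
$$\ell(S/J^{[q]})-\ell\big(S/(J^{[q]}+(z^q))\big)=\ell\big(S/(J^{[q]}:z^q)\big)\leq2q^{n_1}\sum_{m\leq\tau_sq+a+j_0}\ell(R_m).$$
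After division by $q^{n_1+6}$, the right side tends to $2(H^5)\tau_s^6/6!$. Now apply Lemma~\ref{l7}.
\end{proof}

\noindent{\underline{Proof of Theorem~\ref{t3}}}:\quad Choose an integer $u_0\geq2$ with $n=\Delta(u_0)\neq0$, and specialize $(S_A,J_A,z)$ along the map $A\to\Z[1/n]$ given by $u\mapsto u_0$. For every prime $p\nmid n$ the order $N_p$ of $u_0$ mod $p$ is finite. So $z\notin J_p^*$, by Proposition~\ref{p3}~(1). Since $p$ divides $u_0^{N_p}-1$, we have $N_p\to\infty$ as $p\to\infty$. The assertion about the limit therefore follows from Proposition~\ref{p3}~(2).\hfill$\Box$

\end{document}
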